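\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\vep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\nd}{n_{diss}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Exact dissipation rates on the torus]{Exact dissipation rates for toral
automorphisms and nonlinear Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

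\begin{abstract}
We consider volume preserving maps of the torus perturbed by Gaussian or
$\alpha$-stable noise of level $\vep\to0$. For every $C^2$ area preserving
Anosov diffeomorphism of $\IT^2$ we show that the dissipation time is
asymptotic to $\max\{2/h,1/\lam\}\ln(1/\vep)/(2\alpha)$, where $h$ is the
entropy and $\lam$ is the smallest positive Lyapunov exponent of an invariant
measure. In total variation the maximum is replaced by $1/h+1/\lam$. We also
obtain Gaussian cutoff profiles. For all ergodic automorphisms of $\IT^d$,
diagonalizable or not, we find the dissipation time up to a bounded error.
Finally, on $\IT^4$ we show that the rate is discontinuous in the map and is
not determined by Lyapunov exponents.
\end{abstract}
\maketitle

\section{Introduction}

An invertible volume preserving map only rearranges a density, and so conserves
all of its $L^p$ norms. An arbitrarily weak noise changes this, because the map
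carries fluctuations to small scales where the noise erases them. Fannjiang and
Wo{\l}owski \cite{FW} measured the resulting irreversibility by a time scale,
the dissipation time, and computed it for a class of linear maps. Our main
question is which dynamical quantities fix this time when the map is nonlinear.

Let $F$ be a diffeomorphism of $\IT^d=\IR^d/\IZ^d$ preserving the Lebesgue
measure $m$, and let $Uf=f\circ F$. For $\vep>0$ and $\alpha\in(0,1]$ let $G$
multiply the Fourier mode $\mathbf e_k(x)=e^{2\pi ik\cdot x}$ by
$e^{-\vep|k|^{2\alpha}}$. Put $T=GU$ and
\[
 \nd(p,\eta)=\min\{n:\|T^n\|_{p,0}<\eta\},\qquad 1\le p\le\infty,\quad 0<\eta<1,
\]
where $\|\cdot\|_{p,0}$ is the operator norm on $L^p$ functions of mean zero.
The dissipation time proper is $\nd=\nd(2,e^{-1})$. We write
\[
 \sigma=\vep^{1/(2\alpha)},\qquad L=\ln(1/\sigma)=\frac{\ln(1/\vep)}{2\alpha},
\]
so that $\sigma$ is the width of the noise. The symbol $\approx$ means that the
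ratio of the two sides tends to $1$, and $\asymp$ that it stays between two
positive constants.

The main theorem of \cite{FW} is that $\nd\approx L/\hat h$ for ergodic
\emph{diagonalizable} automorphisms, $\hat h$ being the least entropy per
dimension of an irreducible block. The non-diagonalizable case was left open
there. Feng and Iyer \cite{FI} later treated irreducible automorphisms by
algebraic number theory. Shchetka \cite{Sh} proved double exponential mixing
for all ergodic endomorphisms, with an exponent that involves only the weakest
expansion.

For nonlinear maps, Fannjiang, Nonnenmacher and Wo{\l}owski \cite{FNW} proved
$\nd\asymp L$ for $C^3$ Anosov diffeomorphisms and suitable noise kernels.
Their two constants do not match, and both the existence and the value of
$\lim\nd/L$ are listed as unknown in \cite[Chapter 1]{W}. The logarithmic order
has since been reached for certain flows \cite{ELM,TZ}. For piecewise affine
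expanding Bernoulli maps, Iyer, Lu and Nolen \cite{ILN} bounded the dissipation
time between the times associated with the fastest and the slowest branch. They
conjectured that the slowest branch governs the mixing time, and asked about
cutoff and about invertible maps.

We determine the constant for every $C^2$ area preserving Anosov diffeomorphism
of $\IT^2$. Let $h$ be the entropy of $m$ and $\lam$ the smallest positive
Lyapunov exponent of an invariant measure. Then (Theorems \ref{t2} and \ref{t3})
\begin{equation}\label{main}
 \nd(p,\eta)\approx
 \begin{cases}
 \max\{2/h,\ 1/\lam\}\,L,& 1<p<\infty,\\
 (1/h+1/\lam)\,L,& p=1,\infty.
 \end{cases}
\end{equation}
Two mechanisms compete here. Along typical orbits a fluctuation can grow from
size $\sigma$ to size one and shrink back, which takes time $2L/h$. A
fluctuation attached to the least unstable orbit survives for time $L/\lam$.
For $1<p<\infty$ no combination of the two lasts longer. For $p=1,\infty$ the
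second can be followed by half of the first.

For linear maps we answer the question of \cite{FW} in every dimension and
every $L^p$, with a bounded error (Theorem \ref{t1}). A term of order
$\ln\ln(1/\vep)$ appears. One might hope for a version of \eqref{main}, in terms
of Lyapunov exponents, in all dimensions. Theorem \ref{t4} shows that none
exists on $\IT^4$. We do not determine the constant for general nonlinear maps
when $d\ge3$.

The proof of \eqref{main} first moves all the noise to the initial and final
times by two $C^1$-small changes of variables. What remains is to estimate the
maximal correlation between two stopped pieces of a symbolic orbit.

The paper is organized as follows. Section \ref{s2} states the results and
Section \ref{s3} treats automorphisms. Section \ref{s4} reduces noise to
coarse-graining, Section \ref{s5} proves \eqref{main} and its refinements, and
Section \ref{s6} contains the example on $\IT^4$.

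\section{Dissipation time}\label{s2}

\subsection{General remarks}
Let $\Pi f=\int f\,dm$, and let $\|\cdot\|_p$ denote the norm of a function in
$L^p$ or of an operator on $L^p$. We have $Gf(x)=\IE f(x+\sigma\zeta)$ for an
isotropic stable vector $\zeta$ of index $2\alpha$. Its density is smooth,
bounded and radially decreasing, and so has an integrable gradient. Thus
\begin{equation}\label{noise}
 \IE|\zeta|^\alpha<\infty,\qquad \|\nabla Gf\|_p\le C\sigma^{-1}\|f\|_p .
\end{equation}
Put $W_n=G(UG)^n$. Since $T^{n+1}=W_nU$, we have
$\|T^{n+1}\|_{p,0}=\|W_n\|_{p,0}$, and this is nonincreasing in $n$. Moreover
\begin{equation}\label{norms}
 \tfrac12\|W_n-\Pi\|_p\le\|W_n\|_{p,0}\le\|W_n-\Pi\|_p .
\end{equation}
If $\xi_0,\dots,\xi_n$ are independent copies of $\sigma\zeta$, then
$W_nf=\IE\,f\circ\Phi$, where
\begin{equation}\label{Phi}
 \Phi(x)=x_n,\qquad x_0=x+\xi_0,\qquad x_i=F(x_{i-1})+\xi_i .
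\end{equation}
Equivalently $W_nf=\IE\,G\big((Gf)\circ\Phi^\circ\big)$, where $\Phi^\circ$ is
$\Phi$ with $\xi_0=\xi_n=0$. The adjoint of $W_n$ is the same operator built
from $F^{-1}$. The quantity
\[
 d_n=\tfrac12\|T^n-\Pi\|_\infty
\]
is the total variation distance to equilibrium of the Markov chain $T$ from
its worst starting point.

\subsection{Toral automorphisms}
Let $F\in GL(d,\IZ)$ be ergodic, that is, without roots of unity as
eigenvalues. Let $P_j$ be the irreducible factors of its characteristic
polynomial. Let $d_j=\deg P_j$, let $c_j$ be the number of roots of $P_j$ of
modulus one, and let $h_j=\sum_{P_j(\mu)=0}\ln^+|\mu|$. By Kronecker's theorem
$h_j>0$. Set
\[
 \hat h=\min_j h_j/d_j,\qquad \kappa=\min\{c_j/d_j:\ h_j/d_j=\hat h\}.
\]

\begin{thm}\label{t1}
For every ergodic automorphism of $\IT^d$, every $p\in[1,\infty]$ and every
$\eta\in(0,1)$,
\[
 \nd(p,\eta)=\frac{\ln(1/\vep)-\kappa\ln\ln(1/\vep)}{2\alpha\hat h}+O(1).
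\]
\end{thm}

\subsection{Anosov maps}
Let $F$ be a $C^2$ area preserving Anosov diffeomorphism of $\IT^2$. Put
$\varphi=\ln\|DF|_{E^u}\|$, $S_i^j=\sum_{i\le l<j}\varphi\circ F^l$, and
\[
 h=\int\varphi\,dm,\qquad \lam=\min_\mu\int\varphi\,d\mu,\qquad
 \varsigma^2=\lim_{n\to\infty}\frac1n\int(S_0^n-hn)^2dm ,
\]
the minimum being over invariant probability measures. Thus $0<\lam\le h$, and
$h$ is the entropy by Pesin's formula. Let $s_L=\varsigma\sqrt{L/h}$ and let
$\cN$ be the standard normal distribution function.

\begin{thm}\label{t2}
i) For $1<p<\infty$ and $0<\eta<1$,
\[
 \nd(p,\eta)=\max\{2/h,1/\lam\}\,L+O(\sqrt L).
\]
The error is $O(1)$ if $\lam<h/2$ or $\lam=h$.

ii) If $h/2<\lam<h$, $t\in\IR$ and $n=2(L+ts_L)/h+o(\sqrt L)$, then
$\|T^n\|_{2,0}\to\cN(-t)$.
\end{thm}

\begin{thm}\label{t3}
i) For $p\in\{1,\infty\}$ and $0<\eta<1$,
\[
 \nd(p,\eta)=(1/\lam+1/h)\,L+O(\sqrt L).
\]
The error is $O(1)$ if $\lam=h$.

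ii) If $\lam<h$, $t\in\IR$ and $n=L/\lam+(L+ts_L)/h+o(\sqrt L)$, then
$d_n\to\cN(-t)$.
\end{thm}

The leading constants in the two theorems agree only if $\lam=h$, which by
periodic data rigidity \cite{dlL} means that $F$ is $C^1$ conjugate to an
automorphism.

Both regimes of Theorem \ref{t2} occur. For $0\le\omega<1$ let
\[
 F(x,y)=(x+y+u(x),\ y+u(x)),\qquad u(x)=x-\tfrac{\omega}{2\pi}\sin2\pi x .
\]
The matrix $DF$ has determinant one and positive entries, so $F$ is Anosov. The
entries are smallest at the fixed point $0$, so $\cosh\lam=(3-\omega)/2$. The
upper left entry gives $h\ge\int_0^1\ln(1+u')\ge\ln(1+\sqrt3/2)>0.62$. Hence
$\lam<0.3<h/2$ for $\omega\ge0.91$, whereas $\lam/h\to1$ as $\omega\to0$.

For the last theorem let $J=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$
and $B=J^N$, and let $q>1$ be the larger eigenvalue of $B$. On
$\IT^2\times\IT^2$ consider
\[
 F_\tau(x,y)=\big(B^2x,\ By+\tau(\cos2\pi x_1,\sin2\pi x_1)\big).
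\]
Skew products of this kind were used by de la Llave \cite{dlL} to disprove
periodic data rigidity on $\IT^4$. The derivative is block triangular. So each
$F_\tau$ is an analytic volume preserving Anosov diffeomorphism, all of whose
invariant measures have the exponents $\pm\ln q$ and $\pm2\ln q$.

\begin{thm}\label{t4}
If $N$ is large enough, then $\nd=2L/\ln q+O(1)$ for $\tau=0$, while
$\nd=L/\ln q+O(1)$ for every fixed $\tau\ne0$.
\end{thm}

\section{The arithmetic minimization problem}\label{s3}

Let $A$ be the transpose of the automorphism $F$. As observed in \cite{FW},
\[
 T^n\mathbf e_k=e^{-\vep\Sigma_n(k)}\mathbf e_{A^nk},\qquad
 \Sigma_n(k)=\sum_{l=1}^n|A^lk|^{2\alpha}.
\]
Let $M_n$ be the minimum of $\Sigma_n$ on $\IZ^d\setminus\{0\}$.

\begin{prop}\label{p1}
$M_n\asymp n^\kappa e^{2\alpha\hat hn}$.
\end{prop}

The upper bound refines the use of Minkowski's theorem in \cite{FW}. The lower
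bound multiplies Galois conjugates, as \cite{FI} does for irreducible $A$.

\head{Proof.}
Put $\Gamma(\mu)=\sum_{l=1}^n|\mu|^{2\alpha l}$, and let $\Gamma_j$ be the
geometric mean of $\Gamma(\mu)$ over the roots of $P_j$. Then
$\Gamma_j\asymp n^{c_j/d_j}e^{2\alpha nh_j/d_j}$, so we must show
$M_n\asymp\min_j\Gamma_j$.

\head{Upper bound.}
Fix a nonzero integer vector $k_0\in\ker P_j(A)$. The lattice $\IZ[A]k_0$ has
rank $d_j$, and every vector $v$ of its real span is a sum of eigenvectors
$v_\mu$, one for each root of $P_j$. The symmetric convex body
\[
 \{v:\ |v_\mu|\le C_0(\Gamma_j/\Gamma(\mu))^{1/(2\alpha)}\text{ for all }\mu\}
\]
has volume $cC_0^{d_j}$ with $c$ independent of $n$. For large $C_0$ it contains
a nonzero lattice vector $k$, by Minkowski's theorem. Then
$\Sigma_n(k)\le C\sum_\mu\Gamma(\mu)|k_\mu|^{2\alpha}\le C\Gamma_j$.

\head{Lower bound.}
Given $k\in\IZ^d\setminus\{0\}$, let $R$ be the monic polynomial of least degree
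with $R(A)k=0$. It is one of the finitely many monic integer divisors of the
characteristic polynomial, and some $P_j$ divides it. For a root $\mu$ of $P_j$
put $R_\mu(x)=R(x)/(x-\mu)$ and $w_\mu=R_\mu(A)k$. Then $w_\mu\ne0$ and
$Aw_\mu=\mu w_\mu$.

The entries of $w_\mu$ are the values at $\mu$ of integer polynomials which do
not depend on $\mu$. An entry that is nonzero for one root is therefore nonzero
for all, and the product of its values is a nonzero integer. So
$\prod_\mu|w_\mu|\ge1$. On the other hand
\[
 |\mu|^l|w_\mu|=|R_\mu(A)A^lk|\le C|A^lk| ,
\]
whence $\Gamma(\mu)|w_\mu|^{2\alpha}\le C\Sigma_n(k)$. The geometric mean over
$\mu$ gives $\Gamma_j\le C\Sigma_n(k)$. \done

\head{Proof of Theorem \ref{t1}.}
For every $p$,
\[
 e^{-\vep M_n}\le\|T^n\|_{p,0}\le\sum_{k\ne0}e^{-\vep\Sigma_n(k)} .
\]
On $\IR^d$ the function $\Sigma_n$ is homogeneous of degree $2\alpha$ and
satisfies $\Sigma_n(x+y)\le2\Sigma_n(x)+2\Sigma_n(y)$. So the integer translates
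of $\{\Sigma_n<M_n/4\}$ are disjoint. Comparing volumes, at most
$(8r+1)^{d/(2\alpha)}$ integer vectors satisfy $\Sigma_n(k)\le rM_n$. The sum is
therefore at most $Ce^{-\vep M_n}$ when $\vep M_n\ge1$. Thus
$\|T^n\|_{p,0}$ crosses the level $\eta$ while $\vep M_n\asymp1$, and
Proposition \ref{p1} gives the result. \done

\section{From noise to coarse-graining}\label{s4}

In this section and the next, $F$ is as in Theorem \ref{t2}. The constants
$C,c>0$ and $\theta\in(0,1)$ depend only on $F$, $\alpha$ and, where it occurs,
$t$.

\subsection{Structure of Anosov maps of $\IT^2$}
We use three groups of classical facts.

\head{I. Hyperbolicity and distortion} \cite{HP,Fr,KH}.
The map $F$ is topologically conjugate to an automorphism. The bundles
$E^u,E^s$ are spanned by $C^1$ unit vector fields $e^u,e^s$. If
$|x-y|e^{S_0^j(x)}\le c$, then
\begin{equation}\label{dist}
 |F^jx-F^jy|\le C|x-y|e^{S_0^j(x)},\qquad |S_0^j(x)-S_0^j(y)|\le C .
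\end{equation}
Since area is preserved, the same holds with $F^{-j}$ and $S_{-j}^0$, and
$F^{-1}$ has the same $h,\lam,\varsigma$ as $F$. Every orbit segment is shadowed
by a periodic orbit whose period exceeds its length by a bounded amount. Hence
\begin{equation}\label{lam}
 S_i^j\ge\lam(j-i)-C\qquad(i\le j).
\end{equation}

\head{II. Markov partition} \cite{AW,Bo}.
We transport by the conjugacy a fine Markov partition into parallelograms. Let
$\cF_i^j$ be the $\sigma$-algebra generated by the itinerary at times
$i,\dots,j$, trivial if $j<i$. Write $\cF^j=\cF_{-\infty}^j$ and
$\cF_i=\cF_i^\infty$, and let $E_i^j,E^j,E_i$ be the conditional expectations.
For $i\le0\le j$ an atom of $\cF_i^j$ is a curvilinear rectangle of area
$\asymp e^{-S_i^j}$. It has two unstable sides of length $\asymp e^{-S_0^j}$ and
two stable sides of length $\asymp e^{-S_i^0}$. The function
$\tilde S_i^j=E_i^jS_i^j$ satisfies $|\tilde S_i^j-S_i^j|\le C$.

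\head{III. Gibbs property} \cite{Bo,PP}.
In this coding $m$ is the Gibbs measure of a H\"older potential on a mixing
subshift of finite type. Consequently, for all $i,j$ and all $\cF_i$-measurable
integrable $f$,
\begin{equation}\label{gibbs}
 |E^jf-E_i^jf|\le C\theta^{|i-j|}E_i^j|f| .
\end{equation}
In particular, if $i>j$ and $g$ is $\cF^j$-measurable,
\begin{equation}\label{psi}
 \Big|\int gf-\int g\int f\Big|\le C\theta^{i-j}\|g\|_1\|f\|_1 .
\end{equation}
We have $\int(S_0^n-hn)^2\le Cn$. If $\varsigma=0$, then $|S_0^n-hn|\le C$, and
so $\lam=h$. If $\varsigma>0$, then $(S_0^n-hn)/(\varsigma\sqrt n)$ is
asymptotically standard normal, and so $\lam<h$ by \eqref{lam}.

\subsection{Removing the intermediate noise}
For automorphisms, \cite{FW} showed that noise can be replaced by
coarse-graining at the two ends of the evolution. The next lemma allows this
for nonlinear maps.

\begin{lem}\label{l1}
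Let $\Phi$ be given by \eqref{Phi}, and put
\[
 \delta=\sum_{i=0}^n|\xi_i|,\qquad
 \rho=C\sum_{i=0}^n(\theta^i+\theta^{n-i})|\xi_i| .
\]
If $\delta\le c$, there are $C^1$ diffeomorphisms $H,H'$ of $\IT^2$ with
\[
 H'\circ\Phi=F^n\circ H .
\]
Both move points by at most $\rho$, and their derivatives are $I+O(\delta)$,
uniformly in $n$.
\end{lem}

\noindent\textbf{Proof.}
A translation can be absorbed in $H$, so assume $\xi_0=0$. Continue
$x_0,\dots,x_n$ in both directions by true orbits, and set $\xi_i=0$ for the new
indices. The shadowing lemma gives a unique orbit $z_i=F^iz_0$, continuous in
$x$, with $w_i=z_i-x_i=O(\delta)$. We have
\[
 w_i=DF(z_{i-1})w_{i-1}-\xi_i+O(|w_{i-1}|^2).
\]
Solving for the stable part forwards and the unstable part backwards gives
$|w_i|\le C\sum_j\theta_0^{|i-j|}(|\xi_j|+\delta|w_j|)$ with $\theta_0<1$. For
$\theta\in(\theta_0,1)$ and small $\delta$, iteration of this inequality yields
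\begin{equation}\label{w}
 |w_i|\le C\sum_j\theta^{|i-j|}|\xi_j| .
\end{equation}
Define $H(x_0)=z_0$ and $H'(x_n)=z_n$. It remains to estimate the derivatives.

Let $\phi^u,\phi^s$ be the flows of $e^u,e^s$. The point $z_0$ is on the local
unstable leaf of $x_0$, and $z_n$ is on the local stable leaf of $x_n$. So there
are continuous functions $r(x),s(x)=O(\delta)$ with $H(x)=\phi^u_r(x)$ and
\begin{equation}\label{ift}
 F^n(\phi^u_r(x))=\phi^s_s(\Phi(x)).
\end{equation}
They are $C^1$ by the implicit function theorem, as $E^u$ and $E^s$ are
transverse.

We now use the frame $(e^u,e^s)$ and write $v^u$ for the first coordinate of a
vector $v$. The matrix of $DF(z_{i-1})$ is $\mu_iD_i$, where
$D_i=\mathrm{diag}(1,\cdot)$ and all products $D_j\cdots D_i$ are uniformly
bounded. The matrix of the step from $x_{i-1}$ to $x_i$ is $\mu_i(D_i+R_i)$,
with $\|R_i\|\le C(|w_{i-1}|+|w_i|)$. By \eqref{w}, $\sum\|R_i\|\le C\delta$.
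Expanding the product gives $\prod(D_i+R_i)=\prod D_i+O(\delta)$. With
$\mu=\prod\mu_i$ it follows that
\[
 (D\Phi\,v)^u=\mu\,(v^u+O(\delta)),\qquad |v|=1 .
\]
The maps $D\phi^u_r$ and $D\phi^s_s$ are $I+O(\delta)$, and the second preserves
$E^s$. The first coordinate of the derivative of \eqref{ift} therefore reads
\[
 \mu\,\big(v^u+O(\delta)+dr(v)\big)=(1+O(\delta))\,\mu\,(v^u+O(\delta)).
\]
Thus $dr=O(\delta)$ and $DH=I+O(\delta)$. Reversing time gives the same for
$H'$. Both maps are $C^1$-close to the identity, hence diffeomorphisms. \done

From now on $n\le3L/\lam$ and $K$ is a large integer. We write $\err$ for any
quantity with $\lim_{K\to\infty}\limsup_{\vep\to0}|\err|=0$. By \eqref{noise}
and $\alpha\le1$ we have $\IE\delta^\alpha\le CL\sigma^\alpha$ and
$\IE\rho^\alpha\le C\sigma^\alpha$. So with probability $1-\err$,
\begin{equation}\label{good}
 \delta\le\sigma^{1/2},\qquad\rho\le\sigma e^{K/2}.
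\end{equation}

\subsection{Cells at the scale of the noise}
As in \cite{ILN}, we work with cylinders of variable length and comparable
size. Put $\Lambda=L+K$ and
\[
 a=\min\{j\ge0:\tilde S_0^j\ge\Lambda\},\qquad
 b=\min\{j\ge0:\tilde S_{-j}^0\ge\Lambda\}.
\]
Then $S_0^a$ and $S_{-b}^0$ are $\Lambda+O(1)$. By \eqref{lam},
$a,b\le\Lambda/\lam+C$ and
\begin{equation}\label{sand}
 \{S_0^j<\Lambda-C\}\subset\{a>j\}\subset\{S_0^j<\Lambda+C\},
\end{equation}
with a similar statement for $b$. The itinerary from time $-b$ to time $a$
partitions $\IT^2$ into cylinders, which we call \emph{cells}. They have
diameter at most $Ce^{-\Lambda}$ and area at least $ce^{-2\Lambda}$. Let $\cC$ be
the operator of averaging over cells.

\begin{lem}\label{l2}
For $1\le p\le\infty$, $\ \|W_n-\Pi\|_p\le\|\cC U^n\cC-\Pi\|_p+\err$.
\end{lem}

\noindent\textbf{Proof.}
For $u\in C^1$ we have
$|u-\cC u|(x)\le Ce^{2\Lambda}\int_{|y|\le Ce^{-\Lambda}}|u(x+y)-u(x)|\,dy$.
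Hence $\|u-\cC u\|_p\le Ce^{-\Lambda}\|\nabla u\|_p$.

Let $\|f\|_p=\|g\|_{p'}=1$. Then $\int gW_nf$ is the expectation of
$\int Gg\cdot(Gf)\circ\Phi^\circ$. This integral is bounded by one, so we may
assume \eqref{good}. Apply Lemma \ref{l1} to $\Phi^\circ$, and put
$g_1=(Gg)\circ H^{-1}$ and $f_1=(Gf)\circ H'^{-1}$. After the substitution
$z=H(x)$ the integral is $\int g_1U^nf_1+O(\delta)$. The means of $f_1,g_1$ are
within $O(\delta)$ of those of $f,g$, and their norms are at most $1+O(\delta)$.
By \eqref{noise} their gradients have norm at most $C/\sigma$. Replacing
$f_1,g_1$ by $\cC f_1,\cC g_1$ therefore costs $O(e^{-K})$. \done

\section{Proofs of Theorems \ref{t2} and \ref{t3}}\label{s5}

\subsection{Proof of Theorem \ref{t2} i)}\label{s51}
Let $n_*=\max\{2/h,1/\lam\}L$. Put $w=1$ if $\lam<h/2$ or $\lam=h$, and
$w=\sqrt L$ otherwise.

\head{Upper bound.}
Let $\beta=n-b\circ F^n$. The cell of $x$ sees the itinerary only up to time
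$a$, and the cell of $F^nx$ sees it only from time $\beta$ on. Call a pair of
real functions $g,f$ \emph{adapted} if $\|g\|_2,\|f\|_2\le1$, each
$g1_{a=j}$ is $\cF^j$-measurable, and each $f1_{\beta=i}$ is
$\cF_i$-measurable. By Lemma \ref{l2},
\begin{equation}\label{cov}
 \|W_n-\Pi\|_2\le\sup_{g,f\text{ adapted}}|\mathrm{Cov}(g,f)|+\err .
\end{equation}
Suppose $n>\Lambda/\lam+C$, so that $a<n$ and $\beta>0$. Define
\[
 B_1=\{S_a^n<h(n-a)-K\sqrt{n-a}\},\qquad
 B_2=\{S_0^\beta<h\beta-K\sqrt\beta\}.
\]
On $\{a=j\}$ we have $S_a^n=\tilde S_{j+1}^n+O(1)$. By \eqref{psi} and
Chebyshev's inequality, the conditional probability of $B_1$ given $\cF^j$ is at
most $CK^{-2}$ there. So $\int_{B_1}g^2\le CK^{-2}$, however concentrated $g$ may
be. In the same way $\int_{B_2}f^2\le CK^{-2}$. Hence
\begin{equation}\label{bad}
 \int_{B_1\cup B_2}|gf|\le C/K .
\end{equation}

Consider a point outside $B_1\cup B_2$ at which $\beta<a+K$, and let
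$s=\beta+n-a$, so that $0<s<n+K$. With the convention $S_\beta^a=-S_a^\beta$ for
$a<\beta$, \eqref{lam} gives $S_\beta^a\ge\lam(n-s)-CK$. Both
$S_0^\beta+S_\beta^a$ and $S_\beta^a+S_a^n$ are at most $\Lambda+C$. Adding them,
\begin{equation}\label{key}
 hs+2\lam(n-s)-2K\sqrt s\le2L+CK .
\end{equation}
If $\lam<h/2$, the left side is at least $2\lam n-CK^2$. If $\lam\ge h/2$, it is
at least $hn-CK\sqrt L$. If $\lam=h$, then $S_i^j=h(j-i)+O(1)$ and the square
root can be dropped from \eqref{key}. In every case \eqref{key} fails for
$n=\lceil n_*+CK^2w\rceil$ with $C$ large.

For this $n$ we thus have $\beta\ge a+K$ outside $B_1\cup B_2$. Let
$Z=\{(x,y):\beta(y)\ge a(x)+K\}$. Summing \eqref{psi} over the values of $a$ and
$\beta$ gives
\[
 \int_{\beta\ge a+K}gf=\iint_Zg(x)f(y)\,dx\,dy+O(\theta^K).
\]
The case $g=f=1$ shows that the complement of $Z$ has measure at most
$CK^{-2}$. Together with \eqref{bad} and the Cauchy--Schwarz inequality, this
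gives $|\mathrm{Cov}(g,f)|\le C/K$. So $\|W_n-\Pi\|_2=\err$. The norms in $L^1$
and $L^\infty$ are at most $2$, and interpolation gives $\|W_n\|_{p,0}=\err$ for
$1<p<\infty$.

\head{Lower bound from the slowest orbit.}
Let $n_0=\lfloor(L-K)/\lam\rfloor$. Integrating against a minimizing measure, we
find a point with $S_0^{n_0}\le\lam n_0$. Hence some atom $X$ of $\cF_0^{n_0}$
has $m(X)\asymp\sigma e^K$. The boundaries of $X$ and $X'=F^{n_0}X$ have bounded
length, so their $r$-neighbourhoods have area $O(r)$. Assume \eqref{good} and
let $x$ be uniform in $X$. By Lemma \ref{l1}, for any $n$,
\begin{equation}\label{slow}
 \begin{gathered}
 z=H(x)\text{ is uniform in }X\text{ up to }\err\text{ in total variation},\\
 |\Phi(x)-F^nz|\le\sigma e^{K/2}.
 \end{gathered}
\end{equation}
For $n=n_0$ it follows that $\Phi(x)\in X'$ with probability $1-\err$. So
$f=1_{X'}-m(X')$ satisfies $\int_XW_{n_0}f\ge(1-\err)m(X)$. For $p>1$ we also
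have $\|1_X\|_{p'}\|f\|_p\le(1+o(1))m(X)$. Thus $\|W_{n_0}\|_{p,0}\ge1-\err$,
and $\nd(p,\eta)\ge L/\lam-O(1)$.

\head{Lower bound from typical orbits.}
Let $u=1$ on $\{0\le x_1<1/2\}$ and $u=-1$ elsewhere. With
$j=\lfloor n/2\rfloor$ put
\begin{gather*}
 g=u\circ F^j,\qquad f=u\circ F^{j-n},\\
 \Omega=\{S_0^j\le L-K\},\qquad\Omega'=\{S_{j-n}^0\le L-K\}.
\end{gather*}
Under \eqref{good},
\[
 \int g\cdot f\circ\Phi=\int g(H^{-1}z)\,f(H'^{-1}F^nz)\,dz+O(\delta).
\]
Let $z\in\Omega\cap F^{-n}\Omega'$. By \eqref{dist}, both factors evaluate $u$
within $Ce^{-K/2}$ of $F^jz$. So the integrand equals $1$ on this set, apart
from a subset of measure $\err$. Therefore
\[
 \|W_n\|_{p,0}\ge2m(\Omega\cap F^{-n}\Omega')-1-\err .
\]
By Chebyshev's inequality this is $1-\err$ for
$n=\lfloor2L/h-K\sqrt L\rfloor$. If $\lam=h$, it is $1-\err$ already for
$n=\lfloor2L/h-CK\rfloor$. \done

\subsection{Proof of Theorem \ref{t3}}
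Let $j=n-\lfloor L/\lam\rfloor$ and suppose $j\ge L/(2h)$. We claim that
\begin{equation}\label{tv}
 m(S_0^j\le L-CK)-\err\le d_{n+1}\le m(S_0^j\le L+CK)+\err .
\end{equation}
Part ii) then follows from the central limit theorem. Part i) for $p=\infty$
follows from \eqref{norms} and the bounds on $S_0^j-hj$ in III. The case $p=1$
follows by applying \eqref{tv} to $F^{-1}$ and taking adjoints in \eqref{norms}.

\head{Upper bound.}
With $X,Y$ running over cells, Lemma \ref{l2} gives
\[
 d_{n+1}\le\max_X\sum_Y\big(m(Y)-m(F^{-n}Y\mid X)\big)_++\err .
\]
Always $a(X)\le L/\lam+CK$. So if $b(Y)\le j-C'K$ with $C'$ large, then
$a(X)+b(Y)+K\le n$, and by \eqref{psi} the summand is at most $C\theta^Km(Y)$.
By \eqref{sand} for $b$, the other cells have total measure at most
$m(S_{-j}^0\le L+CK)$.

\head{Lower bound.}
Take $n_0,X,X'$ as in \eqref{slow}, and let
$X_1=X\cap\{S_{n_0}^n\le L-K\}$. Let $Z$ be the $\sigma e^{K/2}$-neighbourhood of
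$F^nX_1$. By the backward form of \eqref{dist}, $F^{n_0-n}Z$ lies within
$Ce^{-K/2}$ of $X'$. Hence $m(Z)=\err$. By \eqref{slow},
\[
 d_{n+1}\ge\frac1{m(X)}\int_XW_n1_Z-m(Z)\ge m(X_1\mid X)-\err .
\]
Finally $S_{n_0}^n=\tilde S_{n_0+K}^n+O(K)$ and $n-n_0=j+O(K)$. So \eqref{psi}
gives $m(X_1\mid X)\ge m(S_0^j\le L-CK)-C\theta^K$. \done

\subsection{Proof of Theorem \ref{t2} ii)}
Here $\varsigma>0$ and $hn=2L+2ts_L+o(\sqrt L)$.

\head{Lower bound.}
We use $g1_\Omega$ and $f1_{\Omega'}$ from the end of Section \ref{s51}. The
central limit theorem gives $m(\Omega),m(\Omega')\to\cN(-t)$. Dropping
$\lfloor L^{1/4}\rfloor$ terms from the sums defining these sets changes them by
$o(1)$ in measure. So \eqref{psi} gives $m(\Omega\cap F^{-n}\Omega')\to\cN(-t)^2$
and, after approximating $u$ by cylinder functions, $\int f1_{\Omega'}\to0$.

Under \eqref{good}, \eqref{dist} shows that $H\Omega$ and $\Omega$ differ only
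where $|S_0^j-L+K|\le C$. This set has measure $o(1)$, and the same holds for
$H'\Omega'$ and $\Omega'$. The computation of Section \ref{s51} now gives
\[
 \int g1_\Omega\,W_n(f1_{\Omega'})=\cN(-t)^2+\err .
\]
Dividing by the two $L^2$ norms, $\liminf\|W_n\|_{2,0}\ge\cN(-t)$.

\head{Upper bound.}
We estimate the covariance in \eqref{cov} in four steps. Since $\lam>h/2$, we
have $n>\Lambda/\lam+C$, so \eqref{bad} and \eqref{key} are available.

\smallskip\noindent\emph{Step 1: localization.}
Let $n_\pm=\lfloor n/2\pm C_1K\sqrt L\rfloor$ with $C_1$ large. Consider a point
outside $B_1\cup B_2$ with $\beta\le a$. As $2\lam>h$, \eqref{key} gives
$a-\beta\le CK\sqrt L$. Also $h\beta-K\sqrt\beta\le S_0^\beta\le\Lambda+C$.
Hence $a\le n_+$. Thus
\[
 \{a>n_+\}\subset B_1\cup B_2\cup\{a>n_+,\ \beta>n_+\}.
\]
The event $\{a>n_+\}$ belongs to $\cF^{n_+}$ and has measure at most $CK^{-2}$.
By \eqref{psi}, the integral of $f^2$ over the last set is then at most
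$CK^{-2}$. So $\int_{a>n_+}|gf|\le C/K$, and symmetrically
$\int_{\beta<n_-}|gf|\le C/K$. At a cost $O(1/K)$ in the covariance we may assume
that $g=0$ on $\{a>n_+\}$ and $f=0$ on $\{\beta<n_-\}$.

\smallskip\noindent\emph{Step 2: a grid of projections.}
Let $\ell=\lfloor K^{-3}\sqrt L\rfloor$. For $1\le r\le N$ put
$i_r=n_-+2(r-1)\ell$ and $j_r=i_r+\ell$. Here $N\le CK^4$ is independent of
$\vep$ and such that $j_N\ge n_+$. Define
\[
 \Delta^s=E^{j_s}-E^{j_{s-1}},\qquad\Delta_r=E_{i_r}-E_{i_{r+1}},\qquad
 D_{rs}=\Delta_r\Delta^s,
\]
where $E^{j_0}$ and $E_{i_{N+1}}$ mean $\Pi$. Put $\sM=E_{i_1}^{j_N}-\Pi$.

Write $\doteq$ for equality up to $o(1)$ in the $L^2$ operator norm, with $K$
fixed. Since $|i_r-j_s|\ge\ell$, \eqref{gibbs} and its adjoint give
$E^{j_s}E_{i_r}\doteq E_{i_r}^{j_s}\doteq E_{i_r}E^{j_s}$. So, up to $\doteq$,
the $D_{rs}$ are mutually orthogonal projections which vanish for $r>s$ and sum
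to $\sM$.

Let $\chi_1=1$ and $\chi_s=1_{a>j_{s-1}}$ for $s>1$. Let $\chi'_N=1$ and
$\chi'_r=1_{\beta<i_{r+1}}$ for $r<N$. Then
\[
 \sP=\sum_s\chi_s\Delta^s,\qquad\sQ=\sum_r\chi'_r\Delta_r
\]
are orthogonal projections. By adaptedness and Step 1, $\sP g=g-\Pi g$ and
$\sQ f=f-\Pi f$. Hence $|\mathrm{Cov}(g,f)|\le\|\sP\sQ\|_2$, and
$\sP\sQ\doteq\sP\sM\sQ$. Put $\sA=\sM\sP\sM$ and $\sB=\sM\sQ\sM$. The number
$\|\sP\sM\sQ\|_2^2$ is the spectral radius of $\sQ\sM\sP\sM\sQ$, which equals
that of $\sA\sB$. Therefore
\begin{equation}\label{AB}
 |\mathrm{Cov}(g,f)|^2\le\|\sA\sB\|_2+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: diagonalization.}
Let $\nu(x)=\cN((L-x)/s_L)$. Put $V_{rs}=\tilde S_{i_{r+1}}^{j_{s-1}}$ if
$s\ge r+2$, and $V_{rs}=0$ otherwise. The functions
\[
 p_{rs}=\nu(hi_r+V_{rs}),\qquad q_{rs}=\nu(h(n-j_s)+V_{rs})
\]
commute, as multipliers, with $\Delta_r$ and $\Delta^s$. We claim that
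\begin{equation}\label{diag}
 \Big\|\sA-\sum_{r\le s}p_{rs}D_{rs}\Big\|_2
 +\Big\|\sB-\sum_{r\le s}q_{rs}D_{rs}\Big\|_2\le\frac CK+o(1).
\end{equation}
By symmetry it is enough to treat $\sA$. We have
$\sA D_{rs}\doteq(E_{i_1}^{j_N}\chi_s)D_{rs}$. For $r=s=1$ the multiplier is
$1=p_{11}+O(1/K)$.

Let $s\ge2$. Dropping the last $\lfloor L^{1/4}\rfloor$ terms of $S_0^{i_1}$ and
using \eqref{psi}, we see that $(S_0^{i_1}-hi_1)/s_L$ is asymptotically standard
normal conditionally on $\cF_{i_1}^{j_N}$, uniformly in the condition. By
\eqref{sand}, uniformly on $\IT^2$,
\[
 E_{i_1}^{j_N}\chi_s=\nu\big(hi_1+\tilde S_{i_1}^{j_{s-1}}\big)+o(1).
\]
Put $i=\min\{i_r,j_{s-1}\}$. The range of $D_{rs}$ consists of
$\cF_{i_r}$-measurable functions, and \eqref{psi} gives
\[
 E_{i_r}\big(S_{i_1}^i-h(i-i_1)\big)^2\le CK\sqrt L=o(s_L^2).
\]
Since $|\nu'|\le1/s_L$, we obtain
\[
 \sA D_{rs}\doteq\nu\big(hi+\tilde S_i^{j_{s-1}}\big)D_{rs}
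 =(p_{rs}+e_{rs})D_{rs}.
\]
Here $|e_{rs}|\le C\ell/s_L\le CK^{-3}$, and $e_{rs}$ is
$\cF^{j_{s-1}}$-measurable. The error terms with different $s$ lie, up to
$\doteq$, in the orthogonal ranges of the $\Delta^s$. Using the Cauchy--Schwarz
inequality in $r$ only, their sum has norm at most
$CK^{-3}\sqrt N+o(1)\le C/K+o(1)$. This proves \eqref{diag}.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{diag}, $\|\sA\sB\|_2\le\max_{r\le s}\sup p_{rs}q_{rs}+\err$. By
\eqref{lam}, $V_{rs}\ge\lam(j_s-i_r)-C\ell$. As $2\lam>h$, the arguments of $\nu$
in $p_{rs}$ and $q_{rs}$ add up to at least $hn-C\ell$. The function $\nu$ is
decreasing and log-concave, so
\[
 p_{rs}q_{rs}\le\nu(hn/2-C\ell)^2=\cN(-t)^2+\err .
\]
With \eqref{cov} and \eqref{AB} this gives $\limsup\|W_n\|_{2,0}\le\cN(-t)$.
\done

\section{Discontinuity of the rate in dimension four}\label{s6}

In this section we prove Theorem \ref{t4}. Theorem \ref{t1} gives the case
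$\tau=0$. It also shows that, for any $\tau$, the functions of $x$ alone
dissipate at time $L/\ln q+O(1)$. These functions and their orthogonal
complement are both invariant. It remains to show, for $\tau\ne0$, that $W_n$ has
norm less than $1/e$ on the complement when
\[
 n=\lceil L/\ln q\rceil+2K,
\]
with $K$ large depending on $\tau,N,\alpha$. Below, $C$ and $c$ are absolute
constants.

\head{Reduction to an oscillatory integral.}
Let $e^u,e^s$ be orthonormal eigenvectors of $J$, and let $v^u,v^s$ be the
coordinates of a vector $v$. Put $r=q^{K-n}$, so that $r\le q^{-K}\sigma$. Let
$\cM^u_r$ and $\cM^s_r$ average in $x$ over centred segments of length $r$ in the
directions $e^u$ and $e^s$. Comparing Fourier multipliers, both satisfy
$\|G(I-\cM)\|_2\le C_\alpha q^{-K}$. It is therefore enough to bound
$f\mapsto\cM^u_r((\cM^s_rf)\circ\Phi^\circ)$ by $1/4$, for every realization of
the noise.

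This operator sends the mode $\mathbf e_k(y)$ to the mode $\mathbf e_{B^nk}(y)$,
so we may fix $k\ne0$. Up to a unitary factor it acts in $x$ as
$\cM^u_re^{i\vartheta}\cM^s_\ell$, where $\ell=rq^{2n}=q^{n+K}$ and
\[
 \vartheta(x)=2\pi\tau\sum_{l=0}^{n-1}|k_l|\cos(2\pi m_l\cdot x+\gamma_l).
\]
Here $k_l=B^{n-1-l}k$, $m_l=B^{2l}(1,0)$, and the phases $\gamma_l$ are
arbitrary. The kernel of this operator is the periodization of
$(r\ell)^{-1}e^{i\vartheta(x+v^ue^u)}$ over the displacements $v$ with
$|v^u|\le r/2$ and $|v^s|\le\ell/2$. Its squared Hilbert--Schmidt norm is thus at
most
\begin{equation}\label{HS}
 \frac1{r\ell}\sum_{\substack{\nu\in\IZ^2\\|\nu^u|\le r,\ |\nu^s|\le\ell}}|I(\nu)|,
 \qquad I(\nu)=\int_{\IT^2}e^{i\vartheta(x+\nu^ue^u)-i\vartheta(x)}dx .
\end{equation}
A centred box with sides along $e^u,e^s$ and area $S\ge1$ contains at most $CS$
lattice points, because a power of $J$ makes it nearly square. So the sum has at
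most $Cr\ell$ terms. Those with $|\nu^u|\le r/q$ or $|\nu^s|\le\ell/q$ contribute
at most $C/q$ to \eqref{HS}. We show that the others satisfy
\begin{equation}\label{osc}
 |I(\nu)|\le Cq^{-1/4},
\end{equation}
which completes the proof when $N$ is large.

\head{The amplitudes.}
The phase in $I(\nu)$ is $\Theta(x)=\sum_lb_l\sin(2\pi m_l\cdot x+\gamma'_l)$,
where
\begin{gather*}
 |b_l|=4\pi|\tau|\,|k_l|\,|\sin(\pi\nu^um_l\cdot e^u)|,\\
 \nu^um_l\cdot e^u=q^{2l}\nu^ue^u_1\equiv-q^{-2l}\nu^se^s_1\pmod1 .
\end{gather*}
We have $|k_l|^2=\kappa_+^2q^{2l}+\kappa_-^2q^{-2l}$. The product
$\kappa_+\kappa_-=|k^uk^s|$ is a nonzero integer divided by $\sqrt5$.

Assume first that $\kappa_-\le q^n\kappa_+$. Then $\kappa_+\ge cq^{-n/2}$. Put
$A=|\tau|\kappa_+|\nu^s|$ and $l_1=\lceil(n+K)/2\rceil+1$. Since
$q^{n+K-1}\le|\nu^s|\le q^{n+K}$, we get
\[
 |b_l|\le CAq^{-l}\ \text{ for all }l,\qquad
 |b_l|\ge cAq^{-l}\ \text{ for }l\ge l_1 .
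\]
Moreover $Aq^{-l_1}\ge c|\tau|q^{K/2-3}\ge q^{1/2}$ for large $K$, and $l_1<n$
for small $\vep$. Let $j$ be the largest index in the sum with
$b:=Aq^{-j}\ge q^{1/2}$. Then $j\ge l_1$.

\head{The integral.}
We average along segments in the direction $e^u$. After rescaling, it suffices to
estimate $\int_0^{2\pi}e^{i\Theta(s)}ds$ for
\[
 \Theta(s)=\sum_lb_l\sin(q^{2(l-j)}s+\gamma''_l).
\]
Let $\Theta_0$ be the part with $l\le j$. The terms with $l<j$ contribute
$O(b/q)$ to its first two derivatives. Hence $|\Theta_0'|,|\Theta_0''|\le Cb$,
and $[0,2\pi]$ splits into at most five intervals, on each of which
$|\Theta_0'|\ge cb$ or $|\Theta_0''|\ge cb$. Integration by parts on the former
and van der Corput's lemma \cite[Chapter VIII]{St} on the latter give
\[
 \Big|\int_0^{2\pi}e^{i\Theta_0}ds\Big|\le Cb^{-1/2}\le Cq^{-1/4}.
\]
If $j$ is the last index, this is \eqref{osc}. Otherwise $b<q^{3/2}$, and the
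terms with $l\ge j+2$ have total amplitude $O(bq^{-2})=O(q^{-1/2})$. The factor
$\exp(ib_{j+1}\sin(q^2s+\gamma''_{j+1}))$ equals its mean over a period plus the
derivative of a function of size $O(q^{-2})$. Integrating by parts, we may
replace it by that mean at a cost $O(bq^{-2})$. So \eqref{osc} holds again.

If $\kappa_->q^n\kappa_+$, replace $l$ by $n-l$, the pair $(\kappa_+,\kappa_-)$ by
$(q^{-n}\kappa_-,q^n\kappa_+)$, and $\nu^s$ by $q^{2n}\nu^u$, and average along
$e^s$. The index then runs over $1,\dots,n$, and the argument is unchanged.
\done

\end{document}
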